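\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\begin{document}

\title[Mobility edge for the Laplacian]{A mobility edge for the Laplacian matrix of dense Erd\H{o}s-R\'enyi random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

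\begin{abstract}
We study the eigenvectors of the Laplacian matrix of a dense, possibly inhomogeneous, Erd\H{o}s-R\'enyi random graph on $N$ vertices. For a constant edge probability $p$ we show that the eigenvector of the $k$-th largest eigenvalue is spread over $\max\{1,k^2/N\}$ vertices, up to powers of $\log N$, simultaneously for all $k\le N/2$. Hence there is a sharp localisation transition at the eigenvalues $Np\pm\sqrt{p(1-p)N\log N}$. The same transition occurs in stochastic block models. In the localised phase each eigenvalue is a deterministic function of a single degree, up to a polylogarithmic error, and the eigenvalue statistics are Poisson. For Lipschitz reference graphons with an absolutely continuous degree distribution, almost all eigenvectors are localised. The main tool is a local law that reaches the level spacing, up to logarithms, in the Gaussian tails of the spectrum.
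\end{abstract}
\maketitle

\section{Introduction and main results}

Earlier work is reviewed in Section~\ref{s:back}, and notation is fixed in Section~\ref{s:set}. The theorems that locate the transition appear in Section~\ref{s:edge}, and those that describe the localised phase in Section~\ref{s:loc}. Section~\ref{s:disc} comments on the results and lists what remains open.

\subsection{Background}\label{s:back}

Let $L=D-A$ be the Laplacian matrix of a dense random graph on $N$ vertices. The degree matrix $D$ and the adjacency matrix $A$ both fluctuate on scale $\sqrt N$, and they have opposite effects on the eigenvectors: $D$ favours vectors that sit on one vertex, while $A$ favours vectors that are spread over all vertices. At the top of the spectrum the degrees prevail. Hazra, den Hollander and Markering \cite{HHM} proved a downward and an upward large deviation principle for $\|L\|$ in inhomogeneous Erd\H{o}s-R\'enyi graphs, the latter by comparison with the largest degree, and asked whether $\|L\|$ obeys a central limit theorem. Their work leads to a broader question: \emph{how far into the spectrum do individual degrees govern the Laplacian, and what happens where they cease to do so?}

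The two ends of the picture have been studied. The limiting spectral distribution is the free convolution of a semicircle law and a Gaussian law \cite{BDJ,DJ}; see \cite{CHHS} for inhomogeneous graphs. Huang and Landon \cite{HL} proved a local law, eigenvector delocalisation and GOE statistics in the bulk. The extreme eigenvalues have Gumbel fluctuations when the entries are Gaussian \cite{CLOAP}, and their universality is the subject of \cite{CLO}. Between these regimes lies a Gaussian tail, in which the density of states is polynomially small in $N$. Localisation of Laplacian eigenvectors on vertices of similar degree was observed numerically in \cite{HN}, but to our knowledge no transition has been located.

Rigorous localisation transitions are known in only a few models. These include the adjacency matrix of Erd\H{o}s-R\'enyi graphs of logarithmic degree \cite{ADK1,ADK2} and L\'evy matrices \cite{ABL}. Closer to our setting are Wigner matrices with an \emph{independent} diagonal potential. For those, localisation at the spectral edge was found in \cite{LS}, and the non-ergodic delocalised phase of the Rosenzweig-Porter model, predicted in \cite{KKCA}, was established in \cite{vSW,Ben}. Here we determine the localisation length of every eigenvector of the Laplacian of the dense Erd\H{o}s-R\'enyi graph, and find that it has a mobility edge.

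\subsection{Setting}\label{s:set}

Let $r$ be a symmetric function on $[0,1]^2$ with values in a compact subset of $(0,1)$, the \emph{reference graphon}. Distinct vertices $i,j\in[N]$ are joined independently with probability $p_{ij}=r(\frac iN,\frac jN)$. Write $d_i$ for the degree of $i$, and $d_r(x)=\int_0^1r(x,y)\,\dd y$. Except in Theorem~\ref{t:lip}, we assume that
\begin{equation}\label{block}
r=p_{ab}\text{ on }I_a\times I_b,\text{ for a partition of $[0,1]$ into intervals $I_1,\dots,I_q$ of lengths }\gamma_a>0.
\end{equation}
The case $q=1$ is the homogeneous graph $G(N,p)$. Let $V_a=\{i\colon i/N\in I_a\}$, let $a(i)$ be the block of $i$, and put
\[
s_{ab}=p_{ab}(1-p_{ab}),\qquad \delta_a=\sum_b\gamma_bp_{ab},\qquad v_a=\sum_b\gamma_bs_{ab}.
\]
Degrees in $V_a$ have mean $N\delta_a+O(1)$ and variance $Nv_a+O(1)$. Abbreviate $\ell=\log N$. Fix $\delta\in\{\delta_1,\dots,\delta_q\}$, and define
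\[
\cA=\{a\colon\delta_a=\delta\},\quad V=\bigcup_{a\in\cA}V_a,\quad v=\max_{a\in\cA}v_a,\quad
\cB=\big[N\delta-2\ell\sqrt N,\,N\delta+2\ell\sqrt N\big].
\]
As $\delta$ varies, the bands $\cB$ contain all but at most $q$ eigenvalues of $L$ (see Section~\ref{s:deg}). To keep these outliers away from $\cB$, we assume that
\begin{equation}\label{gap}
\delta\text{ is not an eigenvalue of the $q\times q$ matrix }Q=\big(\delta_a1_{\{a=b\}}-p_{ab}\gamma_b\big)_{a,b}.
\end{equation}
This is automatic for $q=1$, where $Q=0$, $\delta=p$ and $v=p(1-p)$. Finally, set
\begin{equation}
x(\lambda)=\frac{|\lambda-N\delta|}{\sqrt{vN}},\qquad n(\lambda)=\sqrt N\,\e^{-x(\lambda)^2/2}.
\end{equation}
Up to constants, $n(\lambda)$ is the expected number of vertices of $V$ with degree $\lfloor\lambda\rfloor$.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-K})$ for every $K$, and \emph{with high probability} (w.h.p.) if its probability tends to $1$. The constants $c,C>0$, and those implicit in $\asymp$ and $O(\cdot)$, depend only on $r$ and on fixed parameters. We always take $N$ large.

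\subsection{Main theorems: the mobility edge}\label{s:edge}

\begin{theorem}{\bf [Localisation length]}\label{t:main}
Subject to \eqref{block}--\eqref{gap}, w.o.p.\ every unit eigenvector $u$ of $L$ with eigenvalue $\lambda\in\cB$ has the following properties:\\
(i) $\|u\|_\infty\le C\ell^4/(1+n(\lambda))$.\\
(ii) There is a set $S\subset[N]$ with $|S|\le\ell^{200}(1+n(\lambda))^2$ and $\sum_{i\notin S}u(i)^2\le C/\log\ell$.
\end{theorem}

Part (ii) gives $\|u\|_\infty^2\ge1/(2|S|)$, so the two bounds match. Writing $\lambda=N\delta\pm\sqrt{\alpha vN\log N}$, we get
\begin{equation}\label{length}
\|u\|_\infty^{-2}=\ell^{O(1)}\,N^{\max\{1-\alpha,\,0\}}.
\end{equation}
The eigenvalues in $\cB$ extend to $\alpha=2+o(1)$. Eigenvectors are spread over $N^{1-\alpha}$ vertices for $0\le\alpha<1$, and are localised for $\alpha>1$. Thus the \emph{mobility edges} are $N\delta\pm\sqrt{vN\log N}$.

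\begin{corollary}{\bf [Homogeneous graph]}\label{c:hom}
Fix $p\in(0,1)$. For $G(N,p)$, w.o.p.\ and for all $1\le k\le N-1$, every unit eigenvector $u_k$ of the $k$-th largest eigenvalue of $L$ satisfies
\[
\|u_k\|_\infty^{-2}=\ell^{O(1)}\max\Big\{1,\frac{\min\{k,N-k\}^2}{N}\Big\}.
\]
\end{corollary}

These results rest on a local law. For $z=\lambda+\ii\eta$ with $\eta>0$, let $G=(L-z)^{-1}$ and
\begin{equation}\label{defs}
\Gamma=\eta+\im\tr G,\qquad\Psi=\sqrt{\Gamma/\eta},\qquad w_a=z+\sum_{j\in[N]}s_{a,a(j)}G_{jj},\qquad\eta_*(\lambda)=\frac{\ell^8}{1+n(\lambda)}.
\end{equation}
Note that $c\Gamma\le\im w_a\le\Gamma$ and $\Psi^2=1+\|G\|_{\HS}^2$.

\begin{proposition}{\bf [Local law]}\label{p:law}
Subject to \eqref{block}, w.o.p.\ and for all $\lambda\in\cB$ and $\eta_*(\lambda)\le\eta\le\ell\sqrt N$:\\
(a) $\Gamma\asymp\eta+n(\lambda)$.\\
(b) $|w_a-z|\le C\sqrt N/(1+x(\lambda))$ for $a\in\cA$.\\
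(c) $|G_{ii}^{-1}-(d_i-w_{a(i)})|\le C\ell^2\Psi\le C\Gamma/\ell^2$ for $i\in V$.
\end{proposition}

\subsection{Main theorems: the localised phase}\label{s:loc}

We state the results for the upper end of the band. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $L$ in $\cB$, and put
\[
v_a^*=\sum_{b\in\cA}\gamma_bs_{ab},\qquad K_r=\sum_{a\in\cA\colon v_a=v}\gamma_a\,\e^{v_a^*/v}.
\]

\begin{theorem}{\bf [Eigenvalues and degrees]}\label{t:match}
Assume \eqref{block}--\eqref{gap} and fix $\kappa\in(0,\frac12)$. There are deterministic increasing functions $\phi_a=\phi_{a,N}$, $a\in\cA$, with
\begin{equation}\label{phi}
\phi_a(y)=y+[1+o(1)]\,\frac{Nv_a^*}{y-N\delta},\qquad\phi_a'(y)=1+o(1),
\end{equation}
uniformly in $y\ge N\delta+\sqrt{(1+\kappa)vN\ell}$, for which the following holds. Let $\Lambda_{(1)}\ge\Lambda_{(2)}\ge\cdots$ be the numbers $\Lambda_i=\phi_{a(i)}(d_i)$, $i\in V$, in decreasing order. Then w.h.p.\ and for all $k\le N^{1/2-\kappa}$:\\
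(i) $|\lambda_k-\Lambda_{(k)}|\le\ell^{20}$.\\
(ii) Every unit eigenvector of $\lambda_k$ has mass $1-O(1/\ell)$ on a set of at most $1/(2\kappa)$ vertices.
\end{theorem}

\begin{theorem}{\bf [Poisson statistics]}\label{t:poi}
Assume \eqref{block}--\eqref{gap}.\\
(i) For $\alpha\in(1,2)$, the points $N^{(1-\alpha)/2}(\lambda_k-N\delta-\sqrt{\alpha vN\ell})$ converge in law to a Poisson process on $\mathbb R$ with constant intensity $K_r/\sqrt{2\pi v}$.\\
(ii) Let $b_N=N\delta+\sqrt{vN}\big(\sqrt{2\ell}-\frac{\log(4\pi\ell)}{2\sqrt{2\ell}}\big)$. The points $\sqrt{2\ell/(vN)}\,(\lambda_k-b_N)$ converge in law to a Poisson process with intensity $K_r\e^{-t}\dd t$, and the largest has limiting distribution function $\exp(-K_r\e^{-t})$.
\end{theorem}

When the degree function is spread out, localisation takes over almost the whole spectrum.

\begin{theorem}{\bf [Localisation by inhomogeneity]}\label{t:lip}
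Let $r$ be Lipschitz, and suppose that the image of Lebesgue measure under $d_r$ is absolutely continuous. Then w.h.p., in every orthonormal eigenbasis of $L$, all but $o(N)$ eigenvectors have mass $1-o(1)$ on a set of at most $C\ell^9$ vertices.
\end{theorem}

\subsection{Discussion}\label{s:disc}

$\mbox{}$

\medskip\noindent
{\bf 1.} Formula \eqref{length} has a simple interpretation. Near $\lambda$ there are about $n=n(\lambda)$ degrees per unit length, and the corresponding vertices are coupled by matrix entries of order $1$. If $n\ll1$, then the coupling is too weak to mix them. If $n\gg1$, then each level acquires a width $\Gamma\asymp n$, which covers $\Gamma n\asymp n^2$ vertices. This is the mechanism of the Rosenzweig-Porter model \cite{KKCA}. There the phases are selected by an external parameter, whereas here they coexist in the spectrum of one graph.

\medskip\noindent
{\bf 2.} Theorem~\ref{t:match} extends the dominance of the largest degree, used in \cite{HHM}, to the top $N^{1/2-\kappa}$ eigenvalues. By Corollary~\ref{c:hom}, the exponent $\frac12$ is optimal for localisation. If $\delta=\max_a\delta_a$ exceeds all eigenvalues of $Q$, then $\lambda_1=\|L\|$ w.o.p. For such graphons Theorem~\ref{t:poi}(ii) answers the fluctuation question of \cite{HHM}: the limit is Gumbel and not Gaussian. For $q=1$ we have $K_r=\e$. We claim no priority for Theorem~\ref{t:poi}(ii) in that case; see \cite{CLOAP,CLO}.

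\medskip\noindent
{\bf 3.} In Theorem~\ref{t:lip} there are typically $O(1)$ degrees per unit length, so the bulk sits at the mobility edge. For $r(x,y)=\frac12+\varepsilon(x+y)$, almost all eigenvectors are delocalised when $\varepsilon=0$, and almost all are localised for every $\varepsilon\in(0,\frac14)$.

\medskip\noindent
{\bf 4.} Like most local laws since \cite{ESY}, Proposition~\ref{p:law} combines a Schur complement with a continuity argument in $\eta$. The difficulty is that a row of $L$ is not independent of its minor. It shifts the diagonal of the minor by order $1$, which is much larger than $\eta$ deep in the delocalised phase. We remove \emph{two} vertices and exchange their neighbours, which leaves the minor unchanged. Such reshuffling was used for anti-concentration in \cite{Cook} and, for Laplacians, in \cite{CLNW}. Here it yields a self-consistent equation for pairs of vertices, which the Ward identity lets us decouple.

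\medskip\noindent
{\bf 5.} The powers of $\ell$ are not optimised. We expect GOE statistics for all $\alpha<1$, but do not prove this. The critical window $n\asymp1$ and the sparse regime also remain open.

\section{Proof of Proposition~\ref{p:law}}

Section~\ref{s:deg} counts degrees, Section~\ref{s:two} derives the equation for pairs, and Section~\ref{s:boot} solves it.

\subsection{Degrees}\label{s:deg}

Let $P=(p_{ij})_{i,j\in[N]}$, diagonal included, and $W=A-P$. For every reference graphon, Hoeffding's inequality and the standard norm bound for matrices with bounded independent entries give, w.o.p.,
\begin{equation}\label{basic}
\max_i\Big|d_i-\sum_jp_{ij}\Big|\le\ell\sqrt N,\qquad\|W\|\le C\sqrt N.
\end{equation}
Put $\bar D=\diag(Nd_r(\frac iN))$ and $\bar L=\bar D-P$. For block or Lipschitz $r$ it follows that $\|L-\bar L\|\le2\ell\sqrt N$.

Under \eqref{block}, let $\Pi$ be the orthogonal projection onto the vectors that are constant on each block. Then $\bar L$ commutes with $\Pi$, equals $\bar D$ on the kernel of $\Pi$, and acts on its range as $NQ+O(1)$. By Weyl's inequality, all but at most $q$ eigenvalues of $L$ lie in the bands.

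We use the classical local limit theorem. If $Y$ is a sum of between $cN$ and $N$ independent Bernoulli variables with parameters in $[c,1-c]$, then $\max_y\PP(Y=y)\le C/\sqrt N$, and
\begin{equation}\label{llt}
\PP(Y=y)=\frac{1+o(1)}{\sqrt{2\pi\operatorname{Var}Y}}\exp\Big(-\frac{(y-\EE Y)^2}{2\operatorname{Var}Y}\Big)
\end{equation}
uniformly in integers $y$ with $|y-\EE Y|\le N^{3/5}$. (Tilt the law of $Y$ to have mean $y$, and apply the local central limit theorem.) Let $n_a(y)=\sqrt N\exp(-(y-N\delta)^2/(2Nv_a))$, so that $n=\max_{a\in\cA}n_a$.

\begin{lemma}\label{l:count}
W.o.p., for all $a\in\cA$ and all closed intervals $I\subset[N\delta-3\ell\sqrt N,N\delta+3\ell\sqrt N]$ of length at least $1$,
\[
c\int_In_a-C\ell^6\le\#\{i\in V_a\colon d_i\in I\}\le C\int_In_a+C\ell^6.
\]
\end{lemma}

\begin{proof}
Split $V_a$ into $\lceil\ell^4\rceil$ groups of almost equal size, and condition on the edges inside one group $U$. W.o.p.\ all degrees inside $U$ are within $\ell\sqrt{|U|}\le C\sqrt N/\ell$ of their mean. The numbers of neighbours outside $U$ are independent for different $i\in U$, and have variance $Nv_a[1+O(\ell^{-4})]$. By \eqref{llt}, the conditional probability of $d_i=y$ is therefore $\asymp n_a(y)/N$ in the stated range.

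By Chernoff's bound, a sum of independent indicators with mean $\mu$ lies in $[\frac12\mu-\ell^2,2\mu+\ell^2]$ w.o.p. Sum over the groups, and take a union bound over the sets $I\cap\mathbb Z$.
\end{proof}

For $\lambda\in\cB$ write $x=x(\lambda)\le C\ell$ and $n=n(\lambda)$. We will often use that
\begin{equation}\label{slow}
n(y)\asymp n(\lambda)\quad\text{when }|y-\lambda|\le C\sqrt N/(1+x).
\end{equation}
Let $\cN=\{i\in V\colon x(d_i)\ge x/2\}$. By \eqref{basic} and Lemma~\ref{l:count},
\begin{equation}\label{near}
|\cN|\le CN\e^{-x^2/8}+C\ell^6,\qquad|d_i-\lambda|\ge cx\sqrt N\quad\text{for }i\in[N]\setminus\cN.
\end{equation}

\begin{lemma}\label{l:sum}
On the above events, if $x\ge1$, $\rho\ge1$, and the real numbers $y_a$ satisfy $|y_a-\lambda|\le C\sqrt N/x$, then
\[
\sum_{i\in\cN}\frac1{(d_i-y_{a(i)})^2+\rho^2}\le C\Big(\frac n\rho+\frac{\ell^6}{\rho^2}+x^2\e^{-x^2/8}+\frac{\ell^8}N\Big).
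\]
\end{lemma}

\begin{proof}
Consider the vertices with $|d_i-y_{a(i)}|\le\sqrt N/x$. By Lemma~\ref{l:count} and \eqref{slow}, for every $t\ge1$ at most $C(nt+\ell^6)$ of them have $|d_i-y_{a(i)}|\le t$. Summing over $t=2^k\rho$, $k\ge0$, gives the first two terms. The remaining vertices contribute at most $|\cN|x^2/N$.
\end{proof}

\subsection{An equation for two vertices}\label{s:two}

\begin{lemma}\label{l:two}
W.o.p., for all $\lambda\in\cB$, $N^{-1}\le\eta\le\ell\sqrt N$ and all distinct $i,k$ in a common block $V_a$,
\begin{equation}\label{two}
\frac{G_{ii}+G_{kk}+2G_{ik}}{G_{ii}G_{kk}-G_{ik}^2}=d_i+d_k-2w_a+O\big(\ell^2(\Psi+\eta^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=\Psi+\eta^{-1}$.

\medskip\noindent
{\bf 1.} Let $T=\{i,k\}$. Let $L^{(T)}$ be $L$ with the rows and columns in $T$ deleted, and let $G^{(T)}$ be its resolvent, padded with zeros. The matrix $G-G^{(T)}$ has rank at most $2$ by Schur's formula, and norm at most $2/\eta$. Its trace norm is thus at most $4/\eta$, so
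\begin{equation}\label{minor}
\|G^{(T)}\|_{\HS}\le4\Phi,\qquad\sum_j|G_{jj}-G^{(T)}_{jj}|\le4/\eta.
\end{equation}
Put $y_j=A_{ij}-A_{kj}$ for $j\notin T$. The left-hand side of \eqref{two} is the quadratic form of $(G|_{T\times T})^{-1}$ at the vector $(1,-1)$. By Schur's formula it equals
\begin{equation}\label{schur}
d_i+d_k+2A_{ik}-2z-y^\top G^{(T)}y.
\end{equation}

\medskip\noindent
{\bf 2.} Condition on the edges that do not meet $T$, and on the sums $A_{ij}+A_{kj}$, $j\notin T$. This determines $L^{(T)}$ and all $y_j^2$. Because $p_{ij}=p_{kj}$, the non-zero $y_j$ are conditionally independent uniform signs.

For such variables and any fixed matrix $M$, the Hanson-Wright inequality \cite{RV} gives $\PP(|y^\top My-\EE y^\top My|>t\|M\|_{\HS})\le C\e^{-ct}$. Together with Hoeffding's inequality this yields, w.o.p.,
\begin{equation}\label{conc}
\Big|y^\top G^{(T)}y-\sum_{j\notin T}y_j^2G^{(T)}_{jj}\Big|\le C\ell^2\Phi,\qquad\Big|\sum_{j\notin T}y_jf_jG^{(T)}_{jj}\Big|\le C\ell\Phi.
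\end{equation}
Here $f_j=1_{V_b}(j)$ or $f_j=1_{V_b}(j)A_{mj}$, for any block $b$ and any vertex $m\notin T$. These weights are determined by the conditioning.

Take a union bound over $T,b,m$ and over a grid of mesh $N^{-10}$ in $z$. The resolvents are $N^2$-Lipschitz in $z$, and $\Phi\ge1$, so \eqref{conc} holds for all $z$ simultaneously.

\medskip\noindent
{\bf 3.} By \eqref{minor} and \eqref{conc}, $\sum_j(A_{ij}-A_{kj})f_jG_{jj}=O(\ell\Phi)$. Fix $i$ and $m\neq i$, and average this over $k\in V_{a(i)}\setminus\{i,m\}$. W.o.p.\ the average of $A_{kj}$ is $p_{ij}+O(\ell/\sqrt N)$ for all $j$. Since $\sum_j|G_{jj}|\le\sqrt N\Psi$, we obtain
\begin{equation}\label{lin}
\sum_j(A_{ij}-p_{ij})f_jG_{jj}=O(\ell\Phi)
\end{equation}
for every $i$ and both kinds of weights.

Now return to the pair $i,k$, and expand $(A_{ij}-A_{kj})^2=A_{ij}+A_{kj}-2A_{ij}A_{kj}$. By \eqref{lin} we may first replace $A_{ij}$ by $p_{ij}$, taking $m=k$ in the product, and then replace $A_{kj}$ by $p_{kj}=p_{ij}$. Hence
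\[
\sum_j(A_{ij}-A_{kj})^2G_{jj}=2\sum_js_{a,a(j)}G_{jj}+O(\ell\Phi).
\]
With \eqref{minor} and \eqref{conc} this gives $y^\top G^{(T)}y=2(w_a-z)+O(\ell^2\Phi)$. Insert this into \eqref{schur}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:law}}\label{s:boot}

We work on the events of \eqref{basic} and Lemmas~\ref{l:count} and \ref{l:two}, where the argument is deterministic. Fix $\lambda\in\cB$. For $i\in V$ put
\[
h_i=G_{ii}^{-1},\qquad t_i=d_i-w_{a(i)},\qquad\varepsilon_i=h_i-t_i,
\]
and consider the condition
\begin{equation}\label{H}
\max_{i\in V}|\varepsilon_i|\le\Gamma/\ell,\qquad\Gamma\eta\ge\ell^7.
\end{equation}
Schur's formula gives $|h_i-(d_i-z)|\le N/\eta$, and clearly $|w_a-z|\le N/\eta$. So \eqref{H} holds at $\eta=\ell\sqrt N$. In Steps 1--4 we assume \eqref{H} at some $\eta\in[\eta_*(\lambda),\ell\sqrt N]$.

\medskip\noindent
{\bf 1. First consequences.} From \eqref{H} and $\Gamma\ge\eta$ we get $\eta^{-1}\le\Psi\le\ell^{-7/2}\Gamma$ and $\Gamma^2\ge\ell^7$. Moreover $-\im h_i\asymp\Gamma$ and $|h_i|\asymp|t_i|\ge c\Gamma$. Since $\sum_i\im G_{ii}\le\Gamma$, it follows that
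\begin{equation}\label{imG}
\im G_{ii}\asymp\frac{\Gamma}{|t_i|^2}\quad(i\in V),\qquad\sum_{i\in V}|t_i|^{-2}\le C.
\end{equation}
For $j\notin V$ we have $|d_j-z|\ge cN$. Two applications of the resolvent identity give $G_{jj}=(d_j-z)^{-1}+(d_j-z)^{-2}(AGA)_{jj}$, where $|(AGA)_{jj}|\le N\|G\|\le N\Psi$. Therefore
\begin{equation}\label{far}
\sum_{j\notin V}|G_{jj}|\le C\Psi.
\end{equation}

\medskip\noindent
{\bf 2. Proof of (b).} By \eqref{imG}, \eqref{far} and Cauchy-Schwarz, $\sum_j|G_{jj}|\le C\sqrt N+C\Psi$. As $\Psi=o(\Gamma)$, this gives
\begin{equation}\label{crude}
\Gamma\le C(\eta+\sqrt N),\qquad\Psi\le C\ell^{-5/2}\sqrt N,\qquad|w_a-z|\le C\sqrt N.
\end{equation}
This proves (b) for bounded $x$. If $x$ exceeds a large constant, then \eqref{near} and \eqref{crude} imply
\begin{equation}\label{tfar}
|t_i|\ge cx\sqrt N,\qquad i\in V\setminus\cN.
\end{equation}
Applying Cauchy-Schwarz on $\cN$ only, we find $\sum_j|G_{jj}|\le C(\sqrt N/x+\sqrt{|\cN|}+\Psi)\le C\sqrt N/x$.

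\medskip\noindent
{\bf 3. Proof of (a).} For the lower bound it suffices to show $\Gamma\ge cn$. This is clear when $\Gamma\ge\sqrt N/(1+x)$. Otherwise take $a\in\cA$ with $v_a=v$. By (b), \eqref{slow} and Lemma~\ref{l:count}, at least $cn\Gamma-C\ell^6$ vertices $i\in V_a$ satisfy $|d_i-\re w_a|\le\Gamma$. Each of them has $|t_i|^2\le2\Gamma^2$, so \eqref{imG} gives $cn\Gamma-C\ell^6\le C\Gamma^2$. Since $\Gamma^2\ge\ell^7$, we conclude that $n\le C\Gamma$.

For the upper bound with $x$ large, we use \eqref{imG}, \eqref{far}, \eqref{tfar} and Lemma~\ref{l:sum} with $y_a=\re w_a$ and $\rho=\Gamma$:
\[
\Gamma\le\eta+C\Psi+Cn+C\Gamma\Big(\frac{\ell^6}{\Gamma^2}+x^2\e^{-x^2/8}+\frac{\ell^8}N+\frac1{x^2}\Big).
\]
If $x$ exceeds a sufficiently large constant, then the last term and $C\Psi$ together are at most $\Gamma/2$, and so $\Gamma\le C(\eta+n)$. For bounded $x$ we have $n\asymp\sqrt N$, and the bound is in \eqref{crude}.

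\medskip\noindent
{\bf 4. Proof of (c).} Let $R_{ik}=h_ih_kG_{ik}$. By \eqref{basic} and \eqref{crude}, $|h_k|\le C\ell\sqrt N$ for $k\in V$. The Ward identity $\sum_k|G_{ik}|^2=\eta^{-1}\im G_{ii}$ then gives
\[
\sum_{k\in V}|R_{ik}|^2\le C\ell^2N\,\frac{|\im h_i|}{\eta}\le C\ell^2N\Psi^2.
\]
Call a pair of distinct vertices $i,k\in V_a$, $a\in\cA$, \emph{good} if $|R_{ik}|\le C_1\ell\Psi$. For $C_1$ large, each $i\in V_a$ belongs to at most $|V_a|/4$ pairs that are not good. Hence each $i\in V_a$ lies in a triple $i,k,m\in V_a$ all of whose pairs are good.

Equation \eqref{two} can be written as
\[
h_i+h_k+2R_{ik}=\big(t_i+t_k+O(\ell^2\Psi)\big)\Big(1-\frac{R_{ik}^2}{h_ih_k}\Big).
\]
By Step 1, $|t_i+t_k+O(\ell^2\Psi)|\le C|h_ih_k|/\Gamma$. So for a good pair
\[
|\varepsilon_i+\varepsilon_k|\le C\ell^2\Psi+2|R_{ik}|+C|R_{ik}|^2/\Gamma\le C\ell^2\Psi.
\]
Since $2\varepsilon_i=(\varepsilon_i+\varepsilon_k)+(\varepsilon_i+\varepsilon_m)-(\varepsilon_k+\varepsilon_m)$, we get $|\varepsilon_i|\le C\ell^2\Psi$.

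\medskip\noindent
{\bf 5. Continuity.} For $\eta\ge\eta_*(\lambda)$ we have $\eta+n\ge\frac12(1+n)$, so (a) gives $\Gamma\eta\ge c\ell^8$. Consequently $|\varepsilon_i|\le C\ell^2\Psi\le C\Gamma/\ell^2$. Thus, wherever \eqref{H} holds, both of its inequalities are strict. All quantities are continuous in $\eta$, so \eqref{H} holds on all of $[\eta_*(\lambda),\ell\sqrt N]$. This proves the proposition, and shows that \eqref{imG} and \eqref{far} hold on the same domain. \qed

\section{Proof of theorems for the mobility edge}

Theorem~\ref{t:main} is proved in Section~\ref{s:pmain} and Corollary~\ref{c:hom} in Section~\ref{s:phom}. We stay on the event used in Section~\ref{s:boot}.

\subsection{Proof of Theorem~\ref{t:main}}\label{s:pmain}

Take $\eta=\eta_*(\lambda)$. By Proposition~\ref{p:law}(a), $\Gamma\ge c(1+n)$ and $\eta\Gamma\le C\ell^{16}$. The spectral theorem and \eqref{imG} give
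\begin{equation}\label{profile}
u(i)^2\le\eta\im G_{ii}\le\frac{C\eta\Gamma}{(d_i-\re w_{a(i)})^2+\Gamma^2},\qquad i\in V.
\end{equation}

\medskip\noindent
(i) For $i\in V$, \eqref{profile} yields $u(i)^2\le C\eta/\Gamma\le C\ell^8/(1+n)^2$. For $i\notin V$ we have $|u(i)|=|(Au)(i)|/|d_i-\lambda|\le C/\sqrt N$, which suffices because $n\le\sqrt N$.

\medskip\noindent
(ii) If $x^2\le200\log\ell$, then $N\le\ell^{200}n^2$ and we take $S=[N]$. Otherwise put
\begin{equation}\label{S}
\rho=\ell^{18}(1+n),\qquad S=\{i\in V\colon|d_i-\re w_{a(i)}|\le\rho\}.
\end{equation}
Then $\rho\le\sqrt N/x$, so Lemma~\ref{l:count} and \eqref{slow} give $|S|\le C(n\rho+\ell^6)\le C\ell^{18}(1+n)^2$. By \eqref{profile} and Lemma~\ref{l:sum},
\[
\sum_{i\in\cN\setminus S}u(i)^2\le C\ell^{16}\Big(\frac n\rho+\frac{\ell^6}{\rho^2}+x^2\e^{-x^2/8}+\frac{\ell^8}N\Big)\le\frac C{\ell^2}.
\]

To treat the vertices outside $\cN$, we show that $\|Au\|\le C\sqrt N$. The diagonal entries of $D-\bar D$ are $(W\mathbf 1)(i)+O(1)$, so their squares sum to at most $CN^2$. Unit vectors in the range of $\Pi$ have entries $O(N^{-1/2})$. Hence $\|(L-\bar L)\Pi\|\le C\sqrt N$. Since
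\[
(\bar L-\lambda)\Pi u=-\Pi(L-\bar L)u,
\]
assumption \eqref{gap} gives $cN\|\Pi u\|\le C\sqrt N$. Because $P=P\Pi$, we get $\|Au\|\le\|W\|+N\|\Pi u\|\le C\sqrt N$.

Now $(D-\lambda)u=Au$ and \eqref{near} imply $\sum_{i\notin\cN}u(i)^2\le C/x^2$. Altogether,
\begin{equation}\label{mass}
\sum_{i\notin S}u(i)^2\le C/x^2\le C/\log\ell.
\end{equation}
This completes the proof. \qed

\subsection{Proof of Corollary~\ref{c:hom}}\label{s:phom}

For $q=1$ the $N-1$ largest eigenvalues lie in $\cB$. Let $k_*=\min\{k,N-k\}$ and $n=n(\lambda_k)$. By Theorem~\ref{t:main}, it suffices to show that $1+n=\ell^{O(1)}(1+k_*/\sqrt N)$.

Proposition~\ref{p:law}(a) with $\eta=\ell^8$ shows that at most $C\ell^{16}(1+n(\lambda))$ eigenvalues lie within distance $\ell^8$ of any $\lambda\in\cB$. Cover the part of $\cB$ between $\lambda_k$ and the nearer endpoint by such intervals. Since $n(\cdot)$ decreases away from $Np$, we obtain $k_*\le\ell^C\sqrt N(1+n)$.

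For the converse we may assume $n\ge\ell^5$. Let $|\lambda-\lambda_k|\le\sqrt N/\ell$, so that $\lambda\in\cB$ and $n(\lambda)\asymp n$. Take $\eta=C\ell^8/n\ge\eta_*(\lambda)$, and note that $\eta=o(n)$. For fixed $M\ge1$, part (a) gives $\im\tr G\asymp n$ at both $\lambda+\ii\eta$ and $\lambda+\ii M\eta$, with constants independent of $M$.

The eigenvalues at distance more than $M\eta$ from $\lambda$ contribute at most $\frac2M\im\tr G(\lambda+\ii M\eta)$ to $\im\tr G(\lambda+\ii\eta)$. For $M$ large, the interval $[\lambda-M\eta,\lambda+M\eta]$ therefore contains at least $cn\eta$ eigenvalues. So there are at least $cn\sqrt N/\ell$ eigenvalues of $\cB$ on each side of $\lambda_k$, and $k_*\ge cn\sqrt N/\ell$. \qed

\section{Proof of theorems for the localised phase}

Theorems~\ref{t:match}, \ref{t:poi} and \ref{t:lip} are proved in Sections~\ref{s:pmatch}, \ref{s:ppoi} and \ref{s:plip}. Let $\mu_i$ be the spectral measure of $L$ at vertex $i$. Since $\eta\im G_{ii}=\int\eta^2/((t-\lambda)^2+\eta^2)\,\mu_i(\dd t)$, we have the implication
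\begin{equation}\label{peak}
G_{ii}(\lambda+\ii\eta)^{-1}=-\ii\eta\,[1+O(1/\ell)]\quad\Longrightarrow\quad\mu_i([\lambda-\eta,\lambda+\eta])=1-O(1/\ell).
\end{equation}

\subsection{Proof of Theorem~\ref{t:match}}\label{s:pmatch}

Let $m=\lfloor1/(2\kappa)\rfloor+1$. Choose $\alpha\in(1+\kappa,1+2\kappa)$ with $m(\alpha-1)>1$, and $\epsilon>0$ with $(1+3\epsilon)^2<1+\kappa$. Put $\theta=\sqrt{vN\ell}$ and $\cB^+=\cB\cap[N\delta+\sqrt\alpha\,\theta,\infty)$.

\medskip\noindent
{\bf 1. The functions $\phi_a$.} Let $\hat d_j$ be the point of $[N\delta-\theta,N\delta+\theta]$ closest to $d_j$. On the half-plane $\mathbb H=\{y\colon\re y\ge N\delta+(1+\epsilon)\theta\}$ define
\[
F_b(y)=\sum_{j\in V_b}\EE\,\frac1{\hat d_j-y},\qquad b\in\cA.
\]
Then $|F_b|\le C\sqrt{N/\ell}=o(\theta)$ and $|F_b'|\le C/\ell$. For $\re z\ge N\delta+(1+2\epsilon)\theta$, the system
\begin{equation}\label{omega}
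\omega_a=z+\sum_{b\in\cA}s_{ab}F_b(\omega_b),\qquad a\in\cA,
\end{equation}
is therefore the fixed-point equation of a contraction of $\mathbb H^{\cA}$. Its solution $\omega_a(z)$ is holomorphic, real for real $z$, and satisfies $\omega_a'=1+O(1/\ell)$.

Let $\phi_a$ be the inverse of $\omega_a$ on $[N\delta+(1+3\epsilon)\theta,\infty)$, continued to the left with slope $1$. For real $y\in\mathbb H$, bounded convergence gives $F_b(y)=-[1+o(1)]\gamma_bN/(y-N\delta)$, uniformly in $y$. This proves \eqref{phi}.

\medskip\noindent
{\bf 2. Comparison of $w$ and $\omega$.} We claim that w.o.p.
\begin{equation}\label{womega}
w_a(z)=\omega_a(z)+O(\ell^2),\qquad a\in\cA,\quad\lambda\in\cB^+,\quad\eta_*(\lambda)\le\eta\le\ell^8.
\end{equation}
In this range $n\le1$, so $\Gamma\asymp\eta\asymp\ell^8$ and $\Psi\asymp1$. Also $w_a\in\mathbb H$ by Proposition~\ref{p:law}(b). We modify the sum defining $w_a$ in \eqref{defs} in three stages.

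First, by \eqref{imG}, \eqref{far} and Proposition~\ref{p:law}(c), dropping the terms $j\notin V$ and replacing $G_{jj}$ by $1/t_j$ costs $O(\ell^2)$.

Next we replace $d_j$ by $\hat d_j$. By Lemma~\ref{l:count} this affects at most $C\sqrt N$ vertices. Those with $|d_j-\re w_{a(j)}|\ge\sqrt N/\ell$ contribute $O(\ell)$ to $\sum_j|t_j|^{-1}$. The others contribute $O(n\ell+\ell^6/\eta)$, by a dyadic decomposition as in Lemma~\ref{l:sum}. After the replacement, the affected vertices contribute $O(\sqrt N/\theta)$. So this stage costs $O(\ell)$.

Finally, changing one edge changes $\sum_{j\in V_b}(\hat d_j-y)^{-1}$ by at most $C/(N\ell)$ for $y\in\mathbb H$. By McDiarmid's inequality and a grid argument, w.o.p.\ this sum equals $F_b(y)+O(1)$ for all $y\in\mathbb H$ with $|y|\le N^2$.

Thus $(w_a)_{a\in\cA}$ solves \eqref{omega} up to $O(\ell^2)$, and contractivity gives \eqref{womega}.

\medskip\noindent
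{\bf 3. Eigenvectors and vertices.} We have $\omega_a(\lambda+\ii\eta)=\omega_a(\lambda)+\ii\eta[1+O(1/\ell)]$. By \eqref{womega}, the vertices of the set $S$ in \eqref{S} satisfy $|d_i-\omega_{a(i)}(\lambda)|\le3\ell^{18}$. So \eqref{mass} gives:
\begin{itemize}
\item[(I)] A unit eigenvector with eigenvalue $\lambda\in\cB^+$ has mass $1-O(1/\ell)$ on $\{i\in V\colon|\Lambda_i-\lambda|\le\ell^{19}\}$.
\end{itemize}
If $\Lambda_i\in\cB^+$, then $\omega_{a(i)}(\Lambda_i)=d_i$. At $z=\Lambda_i+\ii\ell^8$, Proposition~\ref{p:law}(c) and \eqref{womega} verify the hypothesis of \eqref{peak}. Hence:
\begin{itemize}
\item[(II)] If $\Lambda_i\in\cB^+$, then $\mu_i([\Lambda_i-\ell^8,\Lambda_i+\ell^8])=1-O(1/\ell)$.
\end{itemize}

\medskip\noindent
{\bf 4. Clusters are bounded.} Take a fixed number of distinct vertices $i_1,\dots,i_s\in V$. Given the edges among them, their degrees are independent. So \eqref{llt} yields
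\begin{equation}\label{indep}
\PP(d_{i_1}=y_1,\dots,d_{i_s}=y_s)=[1+o(1)]\prod_{j=1}^s\PP(d_{i_j}=y_j)
\end{equation}
uniformly in integers $y_j\in\cB$.

If $\Lambda_i$ is within $2\ell^{20}$ of $\cB^+$, then $x(d_i)\ge\sqrt{\alpha\ell}-C/\sqrt\ell$, and so $n(d_i)\le CN^{(1-\alpha)/2}$. By \eqref{indep} and a union bound, the probability that some interval of length $\ell^{20}$ meeting $\cB^+$ contains $m$ of the $\Lambda_i$ is at most
\[
\ell^C\sqrt N\,N^{m(1-\alpha)/2}+o(1)=o(1).
\]
Together with (I), this proves part (ii) for all eigenvalues in $\cB^+$.

\medskip\noindent
{\bf 5. Counting.} By (I), every eigenvalue in $\cB^+$ lies in $\bigcup_i[\Lambda_i-\ell^{19},\Lambda_i+\ell^{19}]$. By Step 4, each connected component $J$ of this union that meets $\cB^+$ contains fewer than $m$ of the $\Lambda_i$, and has length at most $2m\ell^{19}\le\ell^{20}$. By \eqref{basic}, no component reaches the upper end of $\cB$.

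For $J\subset\cB^+$, (I) and (II) give
\[
[1-O(1/\ell)]\,\#\{k\colon\lambda_k\in J\}=\sum_{i\colon\Lambda_i\in J}\mu_i(J)=[1-O(1/\ell)]\,\#\{i\colon\Lambda_i\in J\}.
\]
The count on the right is bounded, so the two counts are equal.

Finally, take $\alpha'\in(\alpha,1+2\kappa)$. By Lemma~\ref{l:count}, at least $cN^{1-\alpha'/2}/\sqrt\ell>N^{1/2-\kappa}$ vertices of $V$ have $\Lambda_i\ge d_i\ge N\delta+\sqrt{\alpha'}\theta$. So for $k\le N^{1/2-\kappa}$ the component containing $\Lambda_{(k)}$, and all components above it, lie in $\cB^+$. Counting from the top shows that $\lambda_k$ lies in the same component as $\Lambda_{(k)}$. This proves (i), and also (ii). \qed

\subsection{Proof of Theorem~\ref{t:poi}}\label{s:ppoi}

For (i), apply Theorem~\ref{t:match} with $\kappa<(\alpha-1)/2$. For (ii), any $\kappa$ will do. By Lemma~\ref{l:count}, only $o(N^{1/2-\kappa})$ of the $\Lambda_i$ lie in or above any fixed window on the relevant scale. The error $\ell^{20}$ is negligible on both scales. It therefore suffices to treat the points $\Lambda_i$.

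By \eqref{indep}, the joint factorial moments of their counts in disjoint intervals factorise asymptotically. As for degree sequences \cite{Bol}, Poisson convergence follows once we identify the mean counts.

(i) By \eqref{phi}, the point $\Lambda_i=N\delta+\sqrt{\alpha vN\ell}+tN^{(\alpha-1)/2}$, with $t$ bounded and $i\in V_a$, corresponds to
\[
x(d_i)=\sqrt{\alpha\ell}-\frac{v_a^*/v+o(1)}{\sqrt{\alpha\ell}}.
\]
If $v_a=v$, then by \eqref{llt} the expected number of vertices of $V_a$ with a given such degree is
\[
[1+o(1)]\,\gamma_a\e^{v_a^*/v}\,N^{(1-\alpha)/2}/\sqrt{2\pi v}.
\]
Blocks with $v_a<v$ are negligible. Since $\phi_a'=1+o(1)$, the limiting intensity is $K_r/\sqrt{2\pi v}$.

(ii) By \eqref{llt}, the expected number of $i\in V_a$ with $d_i>b_N+t\sqrt{vN/(2\ell)}$ tends to $\gamma_a\e^{-t}$ if $v_a=v$, and to $0$ if $v_a<v$. By \eqref{phi}, the map $\phi_a$ shifts $t$ by $v_a^*/v+o(1)$. So the expected number of rescaled points in $(t,\infty)$ tends to $K_r\e^{-t}$. The factorial moment argument applies to these half-lines as well, which gives the law of the maximum. \qed

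\subsection{Proof of Theorem~\ref{t:lip}}\label{s:plip}

Write $\bar d_i=Nd_r(\frac iN)$, and let $p_i$ be the $i$-th column of $P$. For real symmetric $H,H'$ and $\im z=\eta$, the resolvent identity gives
\begin{equation}\label{comp}
\|(H'-z)^{-1}f\|\le\big(1+\|H-H'\|/\eta\big)\,\|(H-z)^{-1}f\|.
\end{equation}

\medskip\noindent
{\bf 1. Regular vertices.} Let $\cU$ be the set of $i$ such that $\#\{j\colon|\bar d_j-\bar d_i|\le t\}\le\ell t$ for all $t\ge1$. Let $\pi_r$ be the image of Lebesgue measure under $d_r$.

If $i\notin\cU$, then the Hardy-Littlewood maximal function of $\pi_r$ is at least $c\ell$ on $d_r([\frac{i-1}N,\frac iN])$, because $d_r$ is Lipschitz. By the weak-type inequality, the set where this happens has Lebesgue measure $O(1/\ell)$, and hence $\pi_r$-measure $o(1)$. So $|\cU|=N-o(N)$. Note that an interval of length $t\ge1$ contains at most $\ell t$ of the $\bar d_i$, $i\in\cU$.

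\medskip\noindent
{\bf 2. The mean Laplacian.} Let $\bar G_{i,\eta}=(\bar L-\bar d_i-\ii\eta)^{-1}$. By Step 1 and the spectral theorem,
\[
\sum_{i\in\cU}\eta\|\bar G_{i,\eta}f\|^2\le C\ell\|f\|^2
\]
for every vector $f$ and every $\eta\ge1$. Since $r$ is Lipschitz, telescoping gives $p_i=\sum_{k\ge0}f_{k,i}$, where $\|f_{k,i}\|\le C2^{-k}\sqrt N$ and $f_{k,i}$ depends only on the dyadic interval of length $2^{-k}$ containing $i/N$. By Minkowski's inequality,
\[
\Big(\sum_{i\in\cU}\eta\|\bar G_{i,\eta}p_i\|^2\Big)^{1/2}\le\sum_{k\ge0}\big(C\ell\,2^k4^{-k}N\big)^{1/2}\le C\sqrt{\ell N}.
\]
Sum the squares over dyadic $\eta\in[1,N]$ and apply Markov's inequality. We obtain a deterministic set $\cU'\subset\cU$ of size $N-o(N)$ such that
\begin{equation}\label{coarse1}
\eta\|\bar G_{i,\eta}p_i\|^2\le C\ell^3,\qquad i\in\cU',\ \eta\ge1.
\end{equation}
(For $\eta\ge N$ this is trivial.) We also have
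\begin{equation}\label{coarse2}
\eta\|\bar G_{i,\eta}\|_{\HS}^2=\im\tr\bar G_{i,\eta}\le C\ell,\qquad i\in\cU,\ \eta\ge\sqrt N.
\end{equation}
Indeed, this holds with $\bar D$ in place of $\bar L$, by the definition of $\cU$. Approximating $r$ by a block function splits $P$ into a symmetric matrix of norm $O(\sqrt N)$ and one of rank $O(\sqrt N)$. The first costs a constant factor by \eqref{comp}, and the second changes the trace by $O(\sqrt N/\eta)$.

\medskip\noindent
{\bf 3. One vertex.} Fix $i\in\cU'$. Let $H$ be the Laplacian of the graph with vertex $i$ removed, with eigenvalues $\xi_k$ and orthonormal eigenvectors $g_k$. It is independent of the row $\mathbf a=(A_{ij})_{j\ne i}$. Define
\[
\nu=\sum_k\big(\ell^2+\langle g_k,\EE\mathbf a\rangle^2\big)\delta_{\xi_k},\qquad
\nu_\eta(y)=\int\frac{\eta\,\nu(\dd t)}{(t-y)^2+\eta^2},\qquad M(y)=\sup_{\eta\ge1}\nu_\eta(y).
\]
W.o.p.\ $\|H\oplus\bar d_i-\bar L\|\le C\ell\sqrt N$. On this event, \eqref{comp}--\eqref{coarse2} give $\nu_\eta(\bar d_i)\le C\ell^3$ for all $\eta\ge\ell\sqrt N$.

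Let $J$ and $J'$ be the intervals with centre $\bar d_i$ and radii $2\ell\sqrt N$ and $4\ell\sqrt N$. The last bound shows that $\nu(J')\le C\ell^4\sqrt N$, and that the part of $\nu$ outside $J'$ contributes at most $C\ell^3$ to $M$ on $J$. Moreover, $M$ varies by a bounded factor on unit intervals. So the weak-type inequality shows that at most $C\sqrt N/\ell$ integers $y\in J$ have $M(y)>\ell^5$.

The degree $d_i$ is independent of $H$, lies in $J$ w.o.p., and has point probabilities at most $C/\sqrt N$. Hence $M(d_i)\le\ell^5$ with probability $1-O(1/\ell)$.

By Hoeffding's inequality, w.o.p.\ $|\langle g_k,\mathbf a-\EE\mathbf a\rangle|\le\ell$ for all $k$. The spectral measure of $H$ at $\mathbf a$ is then at most $2\nu$. The minor of $L$ is $L^{(i)}=H+\diag(\mathbf a)$. By \eqref{comp}, its spectral measure at $\mathbf a$ gives mass at most $C\ell^5t$ to $[d_i-t,d_i+t]$ for every $t\ge1$. Summing over $O(\ell)$ dyadic scales, we get
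\[
|\mathbf a^\top(L^{(i)}-z)^{-1}\mathbf a|\le C\ell^6\qquad\text{at }z=d_i+\ii\ell^7.
\]
By Schur's formula, $G_{ii}^{-1}=-\ii\ell^7+O(\ell^6)$. Therefore \eqref{peak} gives
\begin{equation}\label{last}
\EE\,\mu_i([d_i-\ell^7,d_i+\ell^7])\ge1-C/\ell,\qquad i\in\cU'.
\end{equation}

\medskip\noindent
{\bf 4. Conclusion.} For an eigenvector $u$ with eigenvalue $\lambda$, let $S_u=\{i\in\cU'\colon|d_i-\lambda|\le\ell^7\}$. The sum of $\sum_{i\notin S_u}u(i)^2$ over an orthonormal eigenbasis does not depend on the basis. By \eqref{last}, its expectation is at most $N-|\cU'|+CN/\ell=o(N)$. By Markov's inequality, w.h.p.\ all but $o(N)$ eigenvectors have mass $1-o(1)$ on $S_u$.

It remains to bound $|S_u|$. Fix an integer $y$. At most $C\ell^2\sqrt N$ vertices $i\in\cU$ have $|\bar d_i-y|\le2\ell\sqrt N$, and by \eqref{basic} no other vertex of $\cU$ has degree $y$. Split $[N]$ into two halves. Given the edges inside one half, the degrees of its vertices are independent, with point probabilities at most $C/\sqrt N$. By Chernoff's bound, w.o.p.\ at most $C\ell^2$ vertices of $\cU$ have degree $y$, simultaneously for all $y$. Hence $|S_u|\le C\ell^9$. \qed

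\end{document}
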